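\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{\bf Invariant Measures and Hydrodynamic Limit for Random Deposition with Surface Relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study lattice interfaces that grow by adding each particle at the lowest site of a randomly placed finite window. These dynamics are irreversible, their stationary states have no known formula, and their restoring force saturates on steep surfaces. In every dimension we prove that each slope carries exactly one translation invariant stationary measure with integrable gradient. We also prove that the diffusively rescaled height converges to the solution of $\partial_tu=\dv a(\nabla u)$, where $a$ is continuous and strictly monotone. This settles the problem of the hydrodynamic limit for Family's growth model [J. Phys. A 19 (1986), L441--L446] and for greedy two-choice allocation on tori.
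\end{abstract}

\section{Introduction}

In Family's model \cite{Fa}, particles fall on random columns and settle on the lowest column nearby. It is the standard lattice representative of the Edwards--Wilkinson class \cite{EW}. The physical theory of such models assumes that every inclination of the surface determines a steady state, and that the current in this state drives the macroscopic motion \cite{KPS}. Continuum equations for Family's model have been obtained by formal expansions, see \cite{BHH,Vv}. A closely related process is greedy two-choice allocation on a graph, in which each ball goes to the less loaded endpoint of a random edge. The rigorous work on that process concerns the spread of the loads \cite{BF,Ok,PTW}. To our knowledge, neither the uniqueness of the tilted steady states nor a hydrodynamic limit has been proved for either model, in any dimension.

The usual methods do not apply. Entropy methods \cite{KL} need explicit invariant measures. Hamilton--Jacobi limits for monotone growth \cite{Re} give only a uniform translation here, because the growth speed does not depend on the slope. The closest results are those of Funaki and Spohn \cite{FS} for the Ginzburg--Landau interface and of Cardaliaguet, Dirr and Souganidis \cite{CDS} for a continuum analogue without explicit invariant measures. Both have real heights, additive Brownian noise and a strongly monotone drift. In our case the heights are integers, the noise depends on the state, and the drift is bounded and discontinuous.

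The aim of this paper is to classify the steady states and to derive the macroscopic equation for all rules of this kind. No smallness or symmetry is assumed.

A \emph{rule} is a finite set $\mathcal A$ of ordered lists $A=(y_1,\dots,y_k)$ of distinct points of $\Z^d$, with rates $r_A>0$ such that $\sum_Ar_A=1$. The length $k\ge1$ may depend on $A$. The only assumption is the following.
\begin{enumerate}
\item[$(H)$] \emph{Connectedness}: the differences $y-y'$, with $y,y'$ in a common list, generate the group $\Z^d$.
\end{enumerate}
A \emph{mark} is a pair $m=(x,A)\in\Z^d\times\mathcal A$. It has the ordered \emph{window} $W_m=x+A$ and the rate $r_m=r_A$. For $h:\Z^d\to\Z$, let $z_m(h)$ be the first site of $W_m$ at which $h$ attains its minimum over $W_m$. We say that $m$ \emph{selects} this site, and we put
$$\Phi_mh=h+\one_{z_m(h)}.$$
The marks carry independent Poisson clocks of rates $r_m$, and $h$ jumps to $\Phi_mh$ when $m$ rings. This defines a process $h_t$, and also a Markov process on the space $\cX$ of height functions modulo constants. We give $\cX$ the product topology of the differences $h(x)-h(0)$. Write $P_t$ for the semigroup, $L$ for the generator, and $\tau_xh=h(x+\cdot)$.

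A probability measure $\nu$ on $\cX$ is \emph{tempered} if it is translation invariant and $\nu(|\nabla h(0)|)<\infty$. The averages of $\nabla h$ over large cubes then converge a.s.\ and in $L^1$ to the \emph{slope} $S(h)\in\R^d$. Let $\cI$ be the set of tempered measures that are stationary for $P_t$, and let
$$\cI_p=\{\nu\in\cI:\ S=p\ \ \nu\text{-a.s.}\}.$$
With $b_A$ the barycentre of $A$, define
$$j(h)=\sum_Ar_A\big(b_A-z_{(0,A)}(h)\big),\qquad \cE(h)=\sum_Ar_A\big(\avg_Ah-\min_Ah\big).$$
Thus $-j$ is the mass current. The function $j$ takes values in the polytope
$$\mathcal Z=\sum_Ar_A\operatorname{conv}(b_A-A),$$
whose support function is $\sigma(p)=\cE(x\mapsto p\cdot x)$.

\begin{thm}\label{T1}
Let $d\ge1$ and assume $(H)$.
\begin{enumerate}
\item[(i)] For every $p\in\R^d$, the set $\cI_p$ has exactly one element $\mu_p$. The map $p\mapsto\mu_p$ is weakly continuous, and every element of $\cI$ is a mixture of the $\mu_p$.
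\item[(ii)] Suppose that, for some random constant $c$, the field $h_0(x)-p\cdot x-c$ is translation invariant and square integrable. Then $T^{-1}\int_0^T\operatorname{Law}(h_t)\,dt\to\mu_p$ weakly on $\cX$.
\item[(iii)] The map $a(p):=\mu_p(j)$ is a homeomorphism from $\R^d$ onto the interior of $\mathcal Z$. Moreover,
\begin{equation}\label{mono}
(p-q)\cdot\big(a(p)-a(q)\big)>0\quad\text{for }p\ne q,
\end{equation}
\begin{equation}\label{sum}
\sigma(p)\le\mu_p(\cE)=\tfrac12+p\cdot a(p).
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item[(1)] We couple two interfaces through the same clocks, as in \cite{FS,Li}. For integer heights this shows only that two stationary states of equal slope can be made to differ by a $\{0,1\}$-valued field. Such a pair dissipates no energy, so a further argument is needed.
\item[(2)] We follow the extra particles by means of the averaging representation that Okechukwu \cite[Proposition 3.1]{Ok} found for allocation on graphs. Its dissipation degenerates at steep edges. Proposition \ref{key} shows that it nevertheless controls the time-averaged response of every local pattern, at rate $T^{-1/2}$. The technique of deducing uniqueness from such a rate under degenerate dissipation appears in \cite{LT} for singular SPDE.
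\end{enumerate}
\end{rem}

Now run the same dynamics on $(\Z/N\Z)^d$, with $N$ large and initial data independent of the clocks. For $y\in\T^d=\R^d/\Z^d$ put
$$u^N(t,y)=\frac{h_{N^2t}(\lfloor Ny\rfloor)-N^2t}{N}.$$
The limit equation is
\begin{equation}\label{pde}
\partial_tu=\dv a(\nabla u)\ \text{ on }(0,\infty)\times\T^d,\qquad u(0)=u_0.
\end{equation}
For Lipschitz $u_0$, a solution means a continuous distributional solution with $\nabla u$ bounded. Such a solution has $\partial_tu\in L^\infty(H^{-1})$, so by \eqref{mono} the $L^2$ distance between two solutions is nonincreasing. In particular solutions are unique. Their existence is part of the next theorem. For general $u_0\in L^2$, the solution is defined by extending the solution map continuously. We write $\|\cdot\|$ for the norm of $L^2(\T^d)$.

\begin{thm}\label{T2}
Let $d\ge1$ and assume $(H)$. Let $u_0\in L^2(\T^d)$ and $\E\|u^N(0)-u_0\|^2\to0$.
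\begin{enumerate}
\item[(i)] Equation \eqref{pde} has a solution $u$, and for every $T>0$,
$$\lim_{N\to\infty}\ \sup_{t\le T}\E\|u^N(t)-u(t)\|^2=0.$$
\item[(ii)] If $u_0$ is Lipschitz, then for every bounded local $f:\cX\to\R$,
$$f^N(t,y):=\E f\big(\tau_{\lfloor Ny\rfloor}h_{N^2t}\big)\ \longrightarrow\ \mu_{\nabla u(t,y)}(f)$$
weakly-$*$ in $L^\infty((0,\infty)\times\T^d)$. Here heights are extended periodically.
\item[(iii)] The diffusivity is bounded: there is a constant $C$, depending only on the rule, such that
$$(p-q)\cdot\big(a(p)-a(q)\big)\le C|p-q|^2,\qquad p,q\in\R^d.$$
\end{enumerate}
\end{thm}

\begin{rem}
Theorem \ref{T1}(ii) and Theorem \ref{T2}(ii) involve averages over time. We do not claim convergence of the local laws without this averaging, or that $\mu_p$ is ergodic under spatial translations alone. We also do not prove a quadratic lower bound in \eqref{mono}.
\end{rem}

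Section 2 contains the proofs. Section 3 specializes the results to Family's model and to greedy allocation.

\section{Proof of the main results}

Several copies of the process are always driven by the same clocks. Tracing the clocks backwards shows that the state in a finite set at time $t$ depends on the initial state only through a finite random set. This set is determined by the clocks, and its diameter has exponential tails. Consequently $P_t$ is Feller. Also, the processes on large tori, and those with only the clocks in a large box, approximate the process on $\Z^d$ locally, uniformly in the initial state. The same holds for the auxiliary processes below.

By $(H)$, any two sites are joined by a chain of windows in which consecutive windows intersect. Since $\osc_Ah\le|A|(\avg_Ah-\min_Ah)$, we obtain
\begin{equation}\label{coer}
|h(x)-h(0)|\le C_x\sum_{|y|\le C_x}\cE(\tau_yh).
\end{equation}

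A \emph{pattern} on a finite set $\Lambda$ is a height function on $\Lambda$ modulo constants. We shall use the following \emph{support property}. If a stationary law charges a pattern, it charges every pattern obtained from it by finitely many marks with windows in $\Lambda$. Indeed, with positive probability the clocks whose windows meet $\Lambda$ ring during $[0,1]$ exactly in the prescribed sequence. The same is true for pairs of patterns under the coupled dynamics.

\begin{lem}\label{alg}
\begin{enumerate}
\item[(i)] If $y\ne z_m(h)$, then $z_m(h+\one_y)=z_m(h)$. For every $y$, the difference $\Phi_m(h+\one_y)-\Phi_mh$ is the indicator of one site. In particular $\Phi_m$ preserves order.
\item[(ii)] Let $w=h-h'$, $z=z_m(h)$ and $z'=z_m(h')$. If $z\ne z'$, then $w(z')\ge w(z)+1$. Applying $\Phi_m$ to $h$ and $h'$ lowers $\frac12\sum_{W_m}w^2$ by
$$D_m:=\big(w(z')-w(z)-1\big)_+.$$
If $D_m=0$, it permutes the values of $w$ in $W_m$.
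\item[(iii)] If $\osc_{\Z^d}w\ge2$, then some finite sequence of marks, applied to both $h$ and $h'$, has $D_m>0$ at one of its steps.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Raising another site does not change the first minimizer. If $y=z_m(h)$, then $h+\one_y=\Phi_mh$. The assertions follow.

(ii) We have $h(z)\le h(z')$ and $h'(z')\le h'(z)$. If $z\ne z'$, one of these inequalities is strict, because ties are broken by the same order. The new difference is $w+\one_z-\one_{z'}$, which gives the remaining claims.

(iii) Suppose not. Then in every reachable pair each mark permutes the values of $w$ in its window. If one mark is repeated, each of the two height functions eventually becomes flat on the window, and from then on the window is filled cyclically. Once this has happened to both, $w$ takes at most two consecutive values on the window, and each repetition rotates these values by one position. Hence $w$ has oscillation at most one on every window. Moreover, any value present in a window can be moved to any site of that window without changing $w$ outside it.

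Among all reachable pairs, choose sites $x,y$ with $w(x)\ge w(y)+2$ and a chain $W_1\ni x,\dots,W_n\ni y$ with $n$ minimal. Then $y\notin W_1$, so $n\ge2$. Moving the value $w(x)$ into $W_1\cap W_2$ contradicts minimality.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\paragraph{Step 1: Energy identities.}
Any $\nu,\nu'\in\cI$ have a coupling $\pi$ which is translation invariant and stationary for the coupled dynamics. To obtain one, start from $\nu\otimes\nu'$ and take a weak limit point of the time averages. These are tight because their marginals are fixed. Put $D=\sum_Ar_AD_{(0,A)}$, and let primes denote quantities evaluated at $h'$.

\begin{lem}\label{energy}
For such $\nu,\nu',\pi$,
\begin{equation}\label{en}
\nu(\cE)=\tfrac12+\nu(S\cdot j),\qquad \pi(D)=\pi\big((S-S')\cdot(j-j')\big).
\end{equation}
\end{lem}

\begin{proof}
Let $w=h$ for the first identity and $w=h-h'$ for the second, and let $S_w$ be the slope of $w$. Let $\kappa=\kappa_R$ be the uniform probability on $[-R,R]^d\cap\Z^d$, and put $V=w-\kappa*w$. The $L^1$ ergodic theorem gives, as $R\to\infty$,
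\begin{equation}\label{erg}
V(y)-V(y')\to w(y)-w(y')-S_w\cdot(y-y')\ \text{ in }L^1,\qquad \E|V(0)|=o(R).
\end{equation}
For the second claim it suffices, by the symmetry of $\kappa$, that $\E|w(y)-w(0)-S_w\cdot y|=o(|y|)$. This follows on replacing $w$ by $\kappa_K*w$ with $K$ large and fixed. The error is $O_K(1)$ in $L^1$, and the gradient of $\kappa_K*w$ is close to $S_w$ in $L^1$.

Let $\Psi$ be the even function with $\Psi(0)=0$ and $\Psi''=\one_{[-R,R]}$. For the mark $(0,A)$ write $z,z'$ for the sites selected in $h,h'$. This mark adds to $V$ a function $\Delta$. In the first case $\Delta=\one_z-\kappa(\cdot-z)$, and in the second case the same expression for $z'$ is subtracted. The local function $\Psi(V(0))$ is integrable and has bounded jumps. Stationarity and translation invariance therefore give
\begin{equation}\label{stat}
0=\sum_Ar_A\,\E\sum_y\big[\Psi(V(y)+\Delta(y))-\Psi(V(y))\big].
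\end{equation}

Expand each summand to first order. The total remainder is bounded. Since $\sum\kappa^2\to0$ and $V(y)/R\to0$ in probability for $y\in A$, the remainder converges in probability to $\frac12$ in the first case and to $\one_{\{z\ne z'\}}$ in the second.

Put $G=\Psi'(V)$. The linear term is $G(z)-\kappa*G(z)$, minus the same expression at $z'$ in the second case. For $y\in A$,
$$\E|\kappa*G(y)-\kappa*G(0)|\le CR^{-1}\E|V(0)|\to0.$$
Also $\E\,\kappa*G(0)=\E\avg_AG$. Up to $o(1)$, the expected linear term is thus $\E[G(z)-\avg_AG]$ in the first case and $\E[G(z)-G(z')]$ in the second. For $y,y'\in A$, the difference $G(y)-G(y')$ is dominated by $|V(y)-V(y')|$ and equals $V(y)-V(y')$ with probability tending to one. It therefore has the $L^1$ limit in \eqref{erg}. Letting $R\to\infty$ in \eqref{stat} yields
\begin{align*}
0&=\sum_Ar_A\E\big[h(z)-\avg_Ah-S\cdot(z-b_A)+\tfrac12\big],\\
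0&=\sum_Ar_A\E\big[w(z)-w(z')-S_w\cdot(z-z')+\one_{\{z\ne z'\}}\big],
\end{align*}
respectively. By Lemma \ref{alg}(ii), these are the identities \eqref{en}.
\end{proof}

Lemma \ref{alg}(iii) and the support property show that
\begin{equation}\label{interlace}
\pi(D)=0\quad\Longrightarrow\quad\osc_{\Z^d}(h-h')\le1\quad\pi\text{-a.s.}
\end{equation}

\paragraph{Step 2: Extra particles.}
We extend the representation of \cite{Ok} to general windows. A \emph{tag} $M$ is either a mark or a site $x$. In the latter case it is called \emph{dormant}, and we set $z_x(h)=x$ and $\Phi_xh=h+\one_x$. When a mark $n$ rings, the tag becomes $n$ if $z_n(h_{t-})=z_{M_{t-}}(h_{t-})$. Otherwise it does not change. Write $M^m_t$ for the tag started at $m$.

The process started from $\Phi_{M_0}h_0$ is $\Phi_{M_t}h_t$. Indeed, if $n$ and $M$ select different sites, then $\Phi_n\Phi_Mh=\Phi_M\Phi_nh$ by Lemma \ref{alg}(i). If they select the same site, then $\Phi_n\Phi_Mh=\Phi_n\Phi_nh$.

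Let
$$\mathcal C_z(h)=\{\text{marks }m:\ z_m(h)=z\},\qquad c_z(h)=\sum_{m\in\mathcal C_z(h)}r_m.$$
Given a bounded function $\rho_0$ on marks, define $\rho_t$ as follows. Whenever a particle is added at $z$, replace the values of $\rho$ on $\mathcal C_z(h_{t-})$ by their mean with weights $r_m$. If $g(h,m)$ is bounded, local, and zero for all but finitely many $m$, then
\begin{equation}\label{dual}
\E\sum_mr_m\rho_0(m)\,g(h_t,M^m_t)=\E\sum_mr_m\rho_t(m)\,g(h_t,m).
\end{equation}
To prove this, first keep only finitely many marks, and condition on $\rho_0$ and on the whole path of $h$. The marks responsible for the successive depositions are then independent. At a deposition at $z$, the responsible mark has law $r_n/c_z$ on $\mathcal C_z$. Hence the tag is conditionally a Markov chain whose transitions act on densities with respect to $(r_m)$ by the above averaging. This gives \eqref{dual} for finite systems, including tori. The identity passes to $\Z^d$, because the probability that a tag travels a given distance by time $t$ decays exponentially, uniformly in the truncation.

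Fix a finite family $\mathcal N$ of marks whose windows have a connected intersection graph, and let $\Lambda$ be the union of these windows. Let $f$ be the indicator of a pattern $\eta$ on $\Lambda$. By $(H)$, functions of this form determine probability measures on $\cX$. Put $g(h,M)=f(\Phi_Mh)-f(h)$.

\begin{prp}\label{key}
Let $(h_0,\rho_0)$ be translation invariant, with $h_0\in\cX$ and $|\rho_0|\le K$. Then for $T\ge1$,
\begin{equation}\label{decay}
\Big|\frac1T\int_0^T\E\sum_mr_m\rho_t(m)g(h_t,m)\,dt\Big|\le\frac{C_fK}{\sqrt T},
\end{equation}
where $C_f$ does not depend on the initial law.
\end{prp}

\begin{proof}
Let $\delta_z(h,\rho)$ be the oscillation of $\rho$ on $\mathcal C_z(h)$, taken to be zero if this set is empty. Put $\delta(t)=\E\delta_0(h_t,\rho_t)$ and $r_*=\min_Ar_A$. Depositions at $z$ occur at rate $c_z$. By translation invariance,
\begin{align*}
\frac d{dt}\sum_Ar_A\E\rho_t(0,A)^2
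&=-\frac12\E\sum_{m,n\in\mathcal C_0(h_t)}r_mr_n\big(\rho_t(m)-\rho_t(n)\big)^2\\
&\le-r_*^2\,\delta(t)^2.
\end{align*}
The Cauchy--Schwarz inequality gives
\begin{equation}\label{intdelta}
\int_0^{T+1}\delta(t)\,dt\le CK\sqrt T.
\end{equation}

Let $B$ be the set of $h$ whose pattern on $\Lambda$ is $\eta$, or $\eta-\one_z$ for some $z\in\Lambda$. Fix $n_0\in\mathcal N$. We claim that for every mark $m$,
\begin{equation}\label{local}
\E\Big[\one_{\{h_t\in B,\ z_m(h_t)\in\Lambda\}}\,|\rho_t(m)-\rho_t(n_0)|\Big]\le C_f\int_t^{t+1}\delta(s)\,ds.
\end{equation}

Let $h\in B$, $n\in\mathcal N$ and $z\in W_n$. Repeat $n$ until it selects $z$, and stop before anything is added at $z$. This takes at most $\sum_{y\in W_n}(h(z)-h(y)+1)_+\le C_f$ steps. By Lemma \ref{alg}(i), every mark that selected $z$ initially still does so. Thus, if $z_m(h)=z$, a sequence of bounded length from $\mathcal N$ puts $m$ and $n$ in the same class $\mathcal C_z$. The same is true of $n,n'\in\mathcal N$ with $z\in W_n\cap W_{n'}$: perform the procedure for $n$ and then for $n'$. Since $\mathcal N$ is connected, it suffices to estimate the difference of $\rho_t$ across a pair of one of these two kinds.

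Let $(h^k,\rho^k)$, $0\le k\le l$, be the states obtained by applying the corresponding sequence to $(h_t,\rho_t)$. An averaging step changes $\rho$, in supremum norm, by at most its oscillation on the class being averaged. At the end the two marks lie in one class. Hence their initial difference is at most
\begin{equation}\label{word}
2\sum_{k=0}^l\sum_{y\in\Lambda}\delta_y(h^k,\rho^k).
\end{equation}
Let $\Lambda'$ be the union of all windows meeting $\Lambda$, and let $s\in[t+\frac12,t+1]$. Condition on the past at time $t$. With probability at least $c_f>0$, the rings in $(t,s]$ of the clocks whose windows meet $\Lambda'$ are exactly the first $k$ marks of the sequence, in order. On this event $\delta_y(h_s,\rho_s)=\delta_y(h^k,\rho^k)$ for all $y\in\Lambda$. So each term of \eqref{word}, on the event where it is defined, has expectation at most $\delta(s)/c_f$. Averaging over $s$ proves \eqref{local}.

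Only finitely many $m$ contribute to \eqref{decay}, and $g(h,m)=0$ unless $h\in B$ and $z_m(h)\in\Lambda$. By \eqref{local} we may therefore replace $\rho_t(m)$ by $\rho_t(n_0)$, with an error at most $C_f\int_t^{t+1}\delta(s)\,ds$. The integrand becomes $\E[\rho_t(n_0)Lf(h_t)]$. A jump of $\rho_t(n_0)$ caused by a deposition at $z$ has size at most $\delta_z$, so
$$\Big|\E\big[\rho_t(n_0)Lf(h_t)\big]-\frac d{dt}\E\big[\rho_t(n_0)f(h_t)\big]\Big|\le C\delta(t).$$
The derivative integrates to at most $2K$ in absolute value. Now \eqref{intdelta} gives \eqref{decay}.
\end{proof}

\paragraph{Step 3: Uniqueness.}
Let $\nu,\nu'\in\cI_p$. By \eqref{en} and \eqref{interlace}, there is a translation invariant pair $(h,w)$, with $w\in\{0,1\}^{\Z^d}$, such that $h$ has law $\nu$ and $h+w$ has law $\nu'$. Take independent uniform variables $U_x$ on $[0,1]$. For $f$ as above, put
$$h^\theta(x)=h(x)+w(x)\one_{\{U_x\le\theta\}},\qquad F_t(\theta)=\E P_tf(h^\theta).$$
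The quantities $\sup_h|P_tf(h+\one_x)-P_tf(h)|$ are summable in $x$. We may thus differentiate one site at a time and obtain, for $0<\theta<1$,
\begin{equation}\label{russo}
F_t'(\theta)=\E\sum_x\xi(x)\,g(h_t,M^x_t),\qquad \xi(x)=\frac{w(x)\one_{\{U_x>\theta\}}}{1-\theta}.
\end{equation}
Here $h_t$ starts from $h^\theta$, and $M^x$ starts dormant at $x$.

Consider a translation invariant family of tags with nonnegative weights, of mean total weight $\varepsilon$ per site. At any later time, the expected weight of the tags selecting a given site is still $\varepsilon$, by translation invariance. Such a family contributes at most $|\Lambda|\varepsilon$ to a sum like \eqref{russo}. In particular $|F_t'(\theta)|\le|\Lambda|$.

Fix $\theta$ and $\varepsilon>0$. Every site $x$ eventually receives a particle. Otherwise the infinitely many rings of a window containing $x$ would all raise sites of that window with height at most $h_0(x)$, which is impossible. So we can choose $s$ such that the tags still dormant at time $s$ have mean weight at most $\varepsilon$ per site. The other tags have density
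$$\tilde\rho(m)=r_m^{-1}\sum_x\xi(x)\one_{\{M^x_s=m\}},\qquad \sum_Ar_A\E\tilde\rho(0,A)\le1.$$
Choose $K$ such that replacing $\tilde\rho$ by $\tilde\rho\wedge K$ discards mean weight at most $\varepsilon$ per site. Apply the Markov property at time $s$, then \eqref{dual} and Proposition \ref{key} with initial state $(h_s,\tilde\rho\wedge K)$. This gives
$$\limsup_{T\to\infty}\Big|\frac1T\int_0^TF_t'(\theta)\,dt\Big|\le2|\Lambda|\varepsilon.$$
As $\varepsilon$ is arbitrary, stationarity and dominated convergence yield
$$\nu'(f)-\nu(f)=\int_0^1\frac1T\int_0^TF_t'(\theta)\,dt\,d\theta\longrightarrow0.$$
Hence $\nu=\nu'$.

Let $\mathcal P=\{p:\cI_p\ne\emptyset\}$. We have now defined $\mu_p$ and $a(p)$ for $p\in\mathcal P$. Inequality \eqref{mono} holds on $\mathcal P$: its left side is $\pi(D)\ge0$, and by \eqref{interlace} it can vanish only if the slopes agree.

For $\nu\in\cI$, the field $h_t-h_0$ is translation invariant and integrable, so $S(h_t)=S(h_0)$ a.s. Conditioning on $S$ therefore preserves both invariances, and
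\begin{equation}\label{mix}
\nu=\int\mu_q\,\lambda(dq),
\end{equation}
where $\lambda$ is the law of $S$ and is carried by $\mathcal P$. We also have
\begin{equation}\label{interior}
q\cdot\nu(j)<\sigma(q)\qquad\text{for all }q\ne0.
\end{equation}
Indeed, $q\cdot j\le\sigma(q)$ term by term. By $(H)$, the function $y\mapsto q\cdot y$ is nonconstant on some list $A$. By the support property, $(0,A)$ selects each site of $A$ with positive probability.

\paragraph{Step 4: Identification of limits.}
Only first moments of the gradient are available. In a weak limit, part of the slope could therefore escape into rare high steps. The next lemma excludes this, and it also excludes a mixture of different slopes.

\begin{lem}\label{ident}
Let $p\in\R^d$, and let $\nu_n$ be probability measures on $\cX$ such that:
\begin{enumerate}
\item[(a)] $\nu_n(f\circ\tau_x-f)\to0$ and $\nu_n(P_tf-f)\to0$ for all $x$, all $t$ and all bounded local $f$;
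\item[(b)] $\limsup_n\nu_n(\cE\circ\tau_x)<\infty$ and $\nu_n(h(x)-h(0))\to p\cdot x$ for all $x$;
\item[(c)] $\limsup_n\,[\nu_n(\cE)-p\cdot\nu_n(j)]\le\frac12$.
\end{enumerate}
Then $p\in\mathcal P$ and $\nu_n\to\mu_p$ weakly.
\end{lem}

\begin{proof}
The sequence is tight by (b) and \eqref{coer}. Pass to a subsequence with limit $\nu$. By (a), the Feller property and Fatou's lemma, $\nu\in\cI$. Put $\bar p=\nu(S)$ and $J=\nu(j)$. Normalize heights by $h(0)=0$, so that $\nu(h(y))=\bar p\cdot y$.

Let $B_K$ be the event that $|h(y)|\le K$ for all points $y$ of all lists. The function $\cE$ is convex and positively homogeneous on real height functions. By Jensen's inequality,
$$\nu_n(\cE)\ge\nu_n(\cE\one_{B_K})+\cE\big(y\mapsto\nu_n(h(y))-\nu_n(h(y)\one_{B_K})\big).$$
Let $n\to\infty$ and then $K\to\infty$. We obtain
$$\liminf_n\nu_n(\cE)\ge\nu(\cE)+\sigma(p-\bar p).$$
Together with (c) and the first identity in \eqref{en}, this gives
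$$\big[\sigma(p-\bar p)-(p-\bar p)\cdot J\big]+\big[\nu(S\cdot j)-\bar p\cdot J\big]\le0.$$
By \eqref{interior}, the first bracket is positive unless $p=\bar p$, when it is zero. By \eqref{mix}, the second bracket equals
$$\frac12\iint(q-q')\cdot\big(a(q)-a(q')\big)\,\lambda(dq)\lambda(dq').$$
This is positive unless $\lambda$ is a point mass, when it is zero. Hence $\lambda$ is the point mass at $p$, and $\nu=\mu_p$.
\end{proof}

\paragraph{Step 5: Conclusion.}
Let $h_0$ be as in (ii). The field $v_t(x)=h_t(x)-p\cdot x-c-t$ is translation invariant and square integrable. Therefore
\begin{align*}
\frac12\frac d{dt}\E v_t(0)^2
&=\sum_Ar_A\E\big[v_t(z_{(0,A)}(h_t))+\tfrac12-\avg_Av_t\big]\\
&=\tfrac12+p\cdot\E j(h_t)-\E\cE(h_t).
\end{align*}
The time averages $\nu_T$ of the laws of $h_t$ thus satisfy
$$\nu_T(\cE)-p\cdot\nu_T(j)\le\frac12+\frac{\E v_0(0)^2}{2T}.$$
They are translation invariant, have mean gradient $p$, and satisfy $|\nu_T(P_tf-f)|\le2t\|f\|_\infty/T$. Lemma \ref{ident} proves (ii). The choice $h_0(x)=\lfloor p\cdot x+c\rfloor$, with $c$ uniform on $[0,1]$, shows that $\mathcal P=\R^d$. If $p_n\to p$, then $\mu_{p_n}$ satisfies the hypotheses of Lemma \ref{ident} by \eqref{en}. This completes (i).

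Formula \eqref{sum} follows from \eqref{en} and Jensen's inequality. The map $a$ is continuous because $j$ is bounded and local. It is injective by \eqref{mono}, and its values are interior to $\mathcal Z$ by \eqref{interior}. If $J$ is interior to $\mathcal Z$, then
$$p\cdot(a(p)-J)\ge\sigma(p)-p\cdot J-\tfrac12>0$$
on a sufficiently large sphere. Brouwer's theorem gives a solution of $a(p)=J$. Invariance of domain completes (iii). \qed

\subsection{Proof of Theorem \ref{T2}}

Write $v_s=h_s-s$ and $\bar u^N=\E u^N$. Define $j^N$ and $\cE^N$ in the same way as $f^N$. For a function $\varphi$ on the discrete torus we have $\sum_mr_m\avg_{W_m}\varphi=\sum_x\varphi(x)$. Hence, with $z_m=z_m(h_s)$,
\begin{align}
(\partial_s+L)\sum_x\varphi v&=\sum_mr_m\big[\varphi(z_m)-\avg_{W_m}\varphi\big],\label{lin}\\
(\partial_s+L)\,\frac12\sum_x\varphi v^2&=\sum_mr_m\big[\varphi(z_m)\big(v(z_m)+\tfrac12\big)-\avg_{W_m}(\varphi v)\big].\label{quad}
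\end{align}
For smooth $\varphi$ on $\T^d$, Taylor's formula in \eqref{lin} gives
\begin{equation}\label{cons}
\frac d{dt}\,N^{-d}\sum_x\varphi(x/N)\,\bar u^N(t,x/N)=-\int\nabla\varphi\cdot j^N\,dy+O(1/N).
\end{equation}
Taking $\varphi=1$ in \eqref{quad} gives
\begin{equation}\label{glob}
\frac d{dt}\E\|u^N(t)\|^2=1-2\int\cE^N\,dy.
\end{equation}
Thus $\sup_{t\le T}\E\|u^N(t)\|^2$ and $\int_0^T\!\int\cE^N$ are bounded uniformly in $N$.

\paragraph{Step 1: Compactness.}
In this step let $u_0$ be Lipschitz and $h_0(x)=\lfloor Nu_0(x/N)\rfloor$. The dynamics preserves order, commutes with adding integers, and is translation invariant in law. Since $\nabla h_0$ is bounded, it follows that $|\E\nabla h_s|\le C$ for all $s$. Therefore
$$|\bar u^N(t,y)-\bar u^N(t,y')|\le C(|y-y'|+1/N).$$
Applying \eqref{cons} to mollifiers gives asymptotic equicontinuity in time as well. Along a subsequence, $\bar u^N$ converges locally uniformly to a continuous function $u$ with $u(0)=u_0$ and $\nabla u$ bounded.

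We next show that $V_N(t):=\E\|u^N(t)-\bar u^N(t)\|^2$ tends to zero. For a square integrable functional $F$ of a Poisson process $\omega$ with intensity $\lambda$, the Poincar\'e inequality \cite[Chapter 18]{LP} states that
$$\operatorname{Var}F\le\E\int\big(F(\omega\cup\{\zeta\})-F(\omega)\big)^2\lambda(d\zeta).$$
By Lemma \ref{alg}(i), one additional ring changes every later height function by the indicator of one site. The total intensity up to time $N^2t$ is $N^{d+2}t$. Thus
\begin{equation}\label{var}
\operatorname{Var}\int\varphi\,u^N(t)\,dy\le t\,\|\varphi\|_\infty^2N^{-d}.
\end{equation}
By \eqref{coer}, the expected total variation of $u^N(t)$ is at most $C\int\cE^Ndy$. Mollifying $u^N-\bar u^N$ in space at scale $\varepsilon$ therefore changes it by $O(\varepsilon)$ in $L^1(\Omega\times[0,T]\times\T^d)$. The mollified function tends to zero by \eqref{var}. Hence $u^N-\bar u^N\to0$ in this $L^1$ space.

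Since $z_m$ minimizes $v$ on $W_m$,
\begin{align*}
(\partial_s+L)\sum_xv^4&=\sum_mr_m\big[(v(z_m)+1)^4-v(z_m)^4-4\avg_{W_m}v^3\big]\\
&\le C\sum_x(1+v^2).
\end{align*}
So $\E\|u^N(t)\|_{L^4}^4$ is bounded on $[0,T]$, and interpolation gives $\int_0^TV_N\,dt\to0$. Finally, $V_N(0)=0$, and \eqref{glob} shows that for $t'\le t$,
$$V_N(t)\le V_N(t')+t-t'+\|\bar u^N(t')\|^2-\|\bar u^N(t)\|^2.$$
Take $t'=0$ if $t\le\varepsilon$, and otherwise average over $t'\in[t-\varepsilon,t]$. It follows that $\sup_{t\le T}V_N(t)\to0$. Along the subsequence we have proved
\begin{equation}\label{strong}
\sup_{t\le T}\E\|u^N(t)-u(t)\|^2\to0\qquad\text{for every }T.
\end{equation}

\paragraph{Step 2: Local energy balance.}
In Steps 2 and 3 we assume only \eqref{strong}, with $u$ continuous and $\nabla u$ bounded. Fix a bounded local $f$. Pass to a subsequence along which $j^N\to J$ and $f^N\to\bar f$ weakly-$*$. By \eqref{cons}, $\partial_tu=\dv J$.

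Let $\varphi\in C_c^\infty((0,\infty)\times\T^d)$, and use $\varphi(t,\cdot/N)$ in \eqref{quad}. For $m=(x,A)$ and $z=z_m$, we have
\begin{align*}
\varphi(z)v(z)-\avg_{W_m}(\varphi v)
&=v(z)\big(\varphi(z)-\avg_{W_m}\varphi\big)-\avg_{W_m}\big(\varphi\,(v-v(z))\big)\\
&=u^N(t,z/N)\big[\nabla\varphi(t,x/N)\cdot(z-x-b_A)+O(1/N)\big]\\
&\quad-\big[\varphi(t,x/N)+O(1/N)\big]\big(\avg_{W_m}h-\min_{W_m}h\big).
\end{align*}
Sum over $m$ with weights $r_mN^{-d}$, take expectations, and integrate in time. The error terms vanish by the bounds following \eqref{glob}. By \eqref{strong} we may replace $u^N(t,z/N)$ by the deterministic value $u(t,x/N)$. Consequently
\begin{equation}\label{balance}
\lim_N\iint\varphi\,\big(\cE^N-\tfrac12\big)
=\iint\Big(\tfrac12u^2\partial_t\varphi-u\,J\cdot\nabla\varphi\Big)
=\iint\varphi\,J\cdot\nabla u.
\end{equation}
The last equality comes from testing $\partial_tu=\dv J$ with $\varphi u$. This is allowed because, locally in time, $u\in L^2(H^1)$ and $\partial_tu\in L^2(H^{-1})$.

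\paragraph{Step 3: Proof of (i) and (ii).}
Let $(t_0,y_0)$, with $t_0>0$, be a Lebesgue point of $\nabla u$, $J$ and $\bar f$. Denote their values there by $p$, $J_0$ and $f_0$. Let $\varphi_k$ be a smooth nonnegative approximate identity at this point, and define
$$\nu_{k,N}=\iint\varphi_k(t,y)\operatorname{Law}\big(\tau_{\lfloor Ny\rfloor}h_{N^2t}\big)\,dy\,dt.$$
Shifting $\varphi_k$ shows that, for a local function bounded by one, the two errors in Lemma \ref{ident}(a) are at most $C_k|x|/N$ and $C_kt/N^2+o(1)$. The term $o(1)$ compares the torus dynamics with the dynamics on $\Z^d$, and it does not depend on $k$. For fixed $k$ and $x$, summation by parts and \eqref{balance} give, as $N\to\infty$,
$$\nu_{k,N}\big(h(x)-h(0)\big)\to\iint\varphi_k\,x\cdot\nabla u,\qquad
\nu_{k,N}(\cE\circ\tau_x)\to\frac12+\iint\varphi_k\,J\cdot\nabla u.$$
If $N_k$ grows fast enough, the measures $\nu_k=\nu_{k,N_k}$ therefore satisfy (a) and (b), and also
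$$\nu_k(\cE)\to\tfrac12+p\cdot J_0,\qquad\nu_k(j)\to J_0,\qquad\nu_k(f)\to f_0.$$
So (c) holds, and $\nu_k\to\mu_p$. We conclude that
$$J=a(\nabla u),\qquad\bar f=\mu_{\nabla u}(f)\qquad\text{a.e.}$$

Every limit in Step 1 thus solves \eqref{pde}. By uniqueness, the whole sequence converges for the initial data of Step 1. By Lemma \ref{alg}(ii), the $\ell^2$ distance of two coupled interfaces is pathwise nonincreasing, and the solution map of \eqref{pde} is an $L^2$ contraction. Approximating $u_0$ by Lipschitz functions proves (i) in general. If $u_0$ is Lipschitz, (i) supplies the hypothesis of Steps 2 and 3, and (ii) follows.

\paragraph{Step 4: Proof of (iii).}
This step uses a diffusive upper bound for tags, of the kind proved for graphs in \cite{Ok}. Let $u_0$ and $\psi>0$ be smooth. Let $u$ and $u'$ solve \eqref{pde} with data $u_0$ and $u_0+\psi$. Put $\psi(m)=\psi(x/N)$ for $m=(x,A)$.

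Start from $\lfloor Nu_0(\cdot/N)\rfloor$ and run the dynamics with the modified rates $r_m\psi(m)$ for time $\theta N$, where $0\le\theta\le1$. Call the result $h^\theta$. During this preparation put $\tilde v_s=h_s-Nu_0(\cdot/N)-s\psi(\cdot/N)$. For $s\le N$ the subtracted profile has bounded discrete gradient, so $\tilde v(z_m)-\avg_{W_m}\tilde v\le C$. As in \eqref{quad},
$$\frac d{ds}\E\sum_x\tilde v_s^2\le CN^d+\frac CN\,\E\sum_x|\tilde v_s|,$$
with $C$ depending on $u_0$ and $\psi$. Thus $\E\sum_x\tilde v_N^2\le CN^{d+1}$, and the rescaled profile of $h^1$ converges to $u_0+\psi$ in mean square.

Now run the original dynamics from $h^\theta$, together with the averaging process started from $\rho_0=\psi$. Write $(\rho,\psi)=\sum_mr_m\rho(m)\psi(m)$. The forward equation in $\theta$ and \eqref{dual} give
$$\frac d{d\theta}\,\E\sum_x\psi(x/N)h_{N^2t}(x)=N\,\E(\rho_{N^2t},\psi)+O(N^d).$$
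By (i), applied at $\theta=0$ and at $\theta=1$,
\begin{equation}\label{resp}
\int\psi\,\big(u'(t)-u(t)\big)\,dy=\lim_N\int_0^1N^{-d}\,\E(\rho_{N^2t},\psi)\,d\theta.
\end{equation}
Define the nonnegative symmetric form
$$Q_h(\rho,\psi)=\frac12\sum_z\sum_{m,n\in\mathcal C_z(h)}r_mr_n\big(\rho(m)-\rho(n)\big)\big(\psi(m)-\psi(n)\big).$$
Each averaging step is an orthogonal projection. Hence
$$\frac d{ds}\E(\rho_s,\psi)=-\E Q_{h_s}(\rho_s,\psi),\qquad
\frac d{ds}\E(\rho_s,\rho_s)=-\E Q_{h_s}(\rho_s,\rho_s).$$
Let $I=\E(\psi-\rho_{N^2t},\psi)$. Then $0\le(\psi,\psi)-\E(\rho_{N^2t},\rho_{N^2t})\le2I$. By the Cauchy--Schwarz inequality, $I^2\le2I\int_0^{N^2t}\E Q_{h_s}(\psi,\psi)\,ds$. Marks in one class lie a bounded distance apart, so
$$I\le C_0\,tN^d\big(\|\nabla\psi\|^2+o(1)\big)$$
uniformly in $\theta$, where $C_0$ depends only on the rule. From \eqref{resp} and \eqref{pde} we obtain
\begin{equation}\label{up}
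\frac1t\int_0^t\!\int\nabla\psi\cdot\big(a(\nabla u')-a(\nabla u)\big)\le C_0\|\nabla\psi\|^2.
\end{equation}

Testing \eqref{pde} with $u-u_0$ gives
$$\frac1t\int_0^t\!\int\big(a(\nabla u)-a(\nabla u_0)\big)\cdot(\nabla u-\nabla u_0)
\le-\frac1t\int_0^t\!\int a(\nabla u_0)\cdot(\nabla u-\nabla u_0).$$
The right side tends to zero as $t\to0$, because $\nabla u(s)\to\nabla u_0$ weakly. The gradients are bounded, and $a$ is continuous and strictly monotone. Therefore $t^{-1}\int_0^t\!\int|a(\nabla u)-a(\nabla u_0)|\to0$. The same argument applies to $u'$, so \eqref{up} yields
$$\int\nabla\psi\cdot\big(a(\nabla u_0+\nabla\psi)-a(\nabla u_0)\big)\le C_0\|\nabla\psi\|^2.$$
By adding constants and mollifying, this extends to all Lipschitz $\psi$.

Given $p\ne q$, put $\xi=(p-q)/2$ and choose $u_0$ with $\nabla u_0=(p+q)/2$ on a small ball $B$. Take
$$\psi_k(y)=\min\big\{k^{-1}\dist(k\xi\cdot y,2\Z),\ \dist(y,B^c)\big\}$$
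in $B$, and $\psi_k=0$ outside. The gradients $\nabla\psi_k$ are uniformly bounded, and they equal each of $\pm\xi$ on asymptotically half of $B$. Letting $k\to\infty$ gives $\frac12\,\xi\cdot(a(p)-a(q))\le C_0|\xi|^2$. This proves (iii). \qed

\section{Applications}

We begin with Family's model. Particles fall on each site of $\Z^d$ at rate one. A particle stays where it fell if no neighbouring column is lower. Otherwise it moves to a uniformly chosen lowest neighbour.

\begin{prp}
For every $d\ge1$, Family's model satisfies Theorems \ref{T1} and \ref{T2}. Its flux $a$ commutes with the symmetries of the cube and maps $\R^d$ homeomorphically onto $\{J:\sum_i|J_i|<1\}$. The surface current $-a(p)$ points strictly downhill, that is, $p\cdot a(p)>0$ for $p\ne0$. Moreover,
$$\mu_p\Big(h(0)-\min_{|y|\le1}h(y)\Big)=\frac12+p\cdot a(p).$$
\end{prp}

\begin{proof}
Take the $(2d)!$ lists consisting of $0$ followed by its neighbours in some order, with equal rates. Then $(H)$ holds, $b_A=0$, and $\mathcal Z=\operatorname{conv}\{\pm e_i\}$. The dynamics is invariant under the symmetries of the cube, so the uniqueness of $\mu_p$ gives the symmetry of $a$. In particular $a(0)=0$, and \eqref{mono} gives the sign of $p\cdot a(p)$. The last formula is \eqref{sum}, because $\mu_p(\avg_Ah-h(0))=p\cdot b_A=0$.
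\end{proof}

In greedy two-choice allocation, each nearest-neighbour edge receives balls at rate $1/d$. Each ball is assigned to the less loaded endpoint, and ties are broken by a fair coin.

\begin{prp}
For every $d\ge1$, greedy two-choice allocation satisfies Theorems \ref{T1} and \ref{T2}, with
$$a_i(p)=\frac1{2d}\,\mu_p\big(\operatorname{sign}\nabla_ih(0)\big).$$
This flux maps $\R^d$ homeomorphically onto $(-\frac1{2d},\frac1{2d})^d$, and
$$\sum_i\mu_p\big(|\nabla_ih(0)|\big)=d+2d\,p\cdot a(p),\qquad
|2d\,a_i(p)-\operatorname{sign}p_i|\le\frac d{|p_i|}\quad(p_i\ne0).$$
\end{prp}

\begin{proof}
Take the lists $(0,e_i)$ and $(e_i,0)$, each with rate $1/(2d)$. Then $(H)$ holds, and
$$j_i=\frac1{2d}\operatorname{sign}\nabla_ih(0),\qquad\cE=\frac1{2d}\sum_i|\nabla_ih(0)|,\qquad\mathcal Z=\Big[-\frac1{2d},\frac1{2d}\Big]^d.$$
The stated identity is the equality in \eqref{sum}. The inequality in \eqref{sum} reads $\sum_i(|p_i|-2d\,p_ia_i(p))\le d$. Every term of this sum is nonnegative, which gives the last bound.
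\end{proof}

\begin{rem}
Replacing the microscopic gradient by the macroscopic one in $j$ would predict the anisotropic total variation flow $\partial_tu=(2d)^{-1}\sum_i\partial_i\operatorname{sign}(\partial_iu)$. The proposition shows that this flux is approached at steep slopes. At finite slopes the randomness of the arrivals removes its discontinuity: the true flux is continuous and has bounded diffusivity.
\end{rem}

\end{document}
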